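\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\sos}{sos}
\DeclareMathOperator{\vc}{vc}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cor}{cor}
\newcommand{\E}{\mathbf{E}}
\newcommand{\pE}{\widetilde{\mathbf{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Zk}{\mathbb{Z}_k}
\newcommand{\eps}{\varepsilon}
\newcommand{\rulebox}[2]{\begin{center}\fbox{\begin{minipage}{0.95\textwidth}\textbf{#1} #2\end{minipage}}\end{center}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\title{A tight integrality gap for Vertex Cover\\ at linear levels of the Sum-of-Squares hierarchy}
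\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
For every $\eps>0$, we construct $n$-vertex graphs of bounded degree on which $\Omega(n)$ levels of the Sum-of-Squares (Lasserre) hierarchy have integrality gap $2-\eps$ for vertex cover. Both the gap and the order of the number of levels are best possible. To our knowledge, the best previous gap at a linear number of levels was $7/6-\eps$, shown by Schoenebeck (2008). The same construction gives the tight gap $k-\eps$ for $k$-uniform hypergraphs, and an arbitrarily large constant gap for odd cycle transversal.

Each vertex of our graph is a sum of $D$ local scoring functions for a random linear system placed on a high-dimensional expander. Most of the work goes into a concentration bound: the distance from a random such sum to any fixed family of them has variance $O(\sqrt D)$, although the sum has $D$ independent terms.
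\end{abstract}

\section{Introduction}
A \emph{vertex cover} of a graph or hypergraph $H=(W,E)$ is a set of vertices that meets all the edges. Its complement is an \emph{independent set}. We write $n=|W|$, and we let $\vc(H)$ be the least size of a vertex cover. This is the value of the following integer program:
\begin{align*}
\text{minimize}\quad & \textstyle\sum_{w\in W} z_w\\
\text{subject to}\quad & \textstyle\sum_{w\in A} z_w-1\ge 0 && \text{for each $A\in E$,}\\
& z_w\in\{0,1\} && \text{for each $w\in W$.}
\end{align*}
If all edges have size $k$, the LP relaxation is within a factor $k$ of the optimum. For graphs the factor is $2$. A long-standing question is how far the relaxation must be strengthened before this factor drops by a constant.

The strongest of the standard ways to strengthen it is the \emph{Sum-of-Squares} (SoS), or Lasserre, hierarchy. Consider a 0/1 program with linear constraints $Q(z)\ge0$. A \emph{level-$t$ pseudo-expectation} is a real linear functional $\pE$ on the real functions of the 0/1 vector $z$ such that
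$$
\pE[1]=1,\qquad \pE[f^2]\ge0,\qquad \pE[Qf^2]\ge0
$$
for every constraint $Q$ and every polynomial $f$ of degree at most $t$. We write $\sos_t(H)$ for the minimum of $\pE[\sum_w z_w]$ over such functionals, and call $\vc(H)/\sos_t(H)$ the \emph{integrality gap}. Level $n$ is exact. Level $t$ is at least as strong as $t$ rounds of the Sherali--Adams hierarchy or of the Lov\'asz--Schrijver hierarchies LS and LS$_+$ \cite{Lau03}.

For these weaker relaxations, a gap of $2-\eps$ is known in several ranges. It holds for the theta function \cite{KG98}, for $\Omega(\sqrt{\log n/\log\log n})$ rounds of LS$_+$ \cite{GMPT10}, for $n^{\delta}$ rounds of Sherali--Adams \cite{CMM09}, and for $\Omega(n)$ rounds of LS \cite{STT07}, the last improving on \cite{ABLT06}. Here $\delta>0$ is a small constant. For linearly many levels of SoS, the best bound we know of is the following.

\begin{theorem}[\cite{Sch08}]
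For every $\eps>0$ there are a constant $c>0$ and arbitrarily large graphs $H$ with $\vc(H)\ge(7/6-\eps)\sos_{cn}(H)$.
\end{theorem}

Larger gaps, at fewer levels, come from passing SoS solutions through hardness reductions. In this way Tulsiani \cite{Tul09} obtained the gap $1.36$ at level $n^\delta$. On the hardness side, the factor has since risen to $\sqrt2-\eps$ \cite{KMS18}, and a recent preprint \cite{OAI26} announces NP-hardness for the factor $2-\eps$. However, a reduction which raises the instance size to a large power can only give a small power of $n$ levels.

There is also a specific obstacle to starting from Unique Games, as in the conditional hardness results of \cite{KR08,BK10}. Nearly satisfiable unique games can be approximated in subexponential time \cite{ABS15}, and a small power of $n$ levels of SoS suffices for this \cite{BRS11}. So the required gap instances do not exist at linear levels. For vertex cover, the known rounding results are much weaker: Manurangsi and Trevisan \cite{MT18} obtain the ratio $2-1/O(s)$ from about $n/2^{s^2}$ levels.

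\subsection{Outline of our results}
We show that a linear number of levels is needed for any constant improvement over the LP.

\begin{theorem}\label{thm:main}
For every integer $k\ge2$ and every $\eps>0$, there are a constant $c>0$ and arbitrarily large $k$-uniform hypergraphs $H$ with
$$
\vc(H)\ge(1-\eps)n\qquad\text{and}\qquad \sos_{cn}(H)\le(1/k+\eps)n .
$$
The maximum degree of $H$ is bounded in terms of $k$ and $\eps$.
\end{theorem}

Thus the worst-case gap for graphs is $2-o(1)$ at any level $t=o(n)$, along an infinite sequence of sizes. The same follows for Sherali--Adams and LS$_+$. We make no attempt to optimize $c$; by \cite{MT18}, it must tend to zero with $\eps$.

Our graphs in fact look almost bipartite to the hierarchy. The usual program for \textsc{Odd Cycle Transversal} has variables $z_{w,0},z_{w,1}$ for each vertex $w$. Its constraints are $z_{w,0}+z_{w,1}\le1$ for each vertex and $z_{w,i}+z_{w',i}\le1$ for each edge $ww'$ and each $i$. It minimizes $\sum_w(1-z_{w,0}-z_{w,1})$.

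\begin{theorem}\label{thm:oct}
For $k=2$, the graphs in Theorem~\ref{thm:main} can be chosen so that level $cn$ of SoS for \textsc{Odd Cycle Transversal} has value at most $\eps n$, while every odd cycle transversal has at least $(1-2\eps)n$ vertices.
\end{theorem}

Here is the idea for graphs. We begin with a linear system which is far from satisfiable, but which SoS cannot refute. Each equation is seen by $D$ overlapping \emph{views} of constant size. Give every local solution of each view a weight in $[-1,1]$, and let the \emph{score} $F(p)$ of an assignment $p$ be the sum of its $D$ weights. The vertices are such score functions, and $F,F'$ are adjacent if $\|F+F'\|_\infty\le2\tau$, for a margin $\tau\ll\sqrt D$. For each $p$, the vertices with $F(p)>\tau$ are independent. If $p$ were a solution, they would make up nearly half of the graph. This gives the SoS solution.

To rule out a large independent set $I$, we study the distance from a random $F$ to $I$. This distance is zero at each $F\in I$ and is large at $-F$, so its variance is of order at least $\tau^2$. Locally, it behaves like the score of a single assignment $p$.

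Now remove any one of the $D$ views. The distance changes by at most $1$. We deduce that, if the variance is much larger than $\sqrt D$, then the other $D-1$ views often determine a short list containing the values of $p$ on the equation. Crucially, this holds for all $D$ choices of the removed view at once. The views are nearly independent, so the lists cannot really depend on any of them. We obtain global short lists which satisfy too many equations. So $I$ cannot exist when $D^{1/4}\ll\tau\ll D^{1/2}$.

Several ingredients are borrowed. The linear system uses local codes on an expander, as in \cite{SS96}, and its pseudo-expectation follows \cite{Gri01,Sch08,Tul09}. Letting a label describe a whole neighborhood comes from Dinur's powering step \cite{Din07}. Passing from local to global lists on a high-dimensional expander is in the spirit of the agreement tests of \cite{DK17,DD19}. Such expanders were used for other SoS lower bounds in \cite{DFHT21,HL22}. Joining nearly antipodal points is the classical source of gaps for vertex cover \cite{KG98}. Finally, we do not rely on \cite{OAI26} and have not examined its proof, so we claim no priority for the score construction as a hardness gadget. Our contribution is the gap at linear level.

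\subsection{Notation}
We write $[D]=\{1,\dots,D\}$, and $\Zk$ for the integers modulo $k$. For a real function $F$, we write $\|F\|$ for the supremum of $|F|$. For a finite nonempty set $\mathcal S$ of functions, $\dist(F,\mathcal S)=\min_{F'\in\mathcal S}\|F-F'\|$. The Euclidean norm is $\|\cdot\|_2$. For a tuple $(u_1,\dots,u_D)$, we write $u_{-j}$ for the tuple with $u_j$ left out.

A \emph{constant} is a quantity that depends only on $k$ and $\eps$. We assume throughout that $\eps<1/2$.

\section{Preliminaries}\label{sec:prelim}
We need one external result, on the existence of high-dimensional expanders, and three elementary facts. The three facts are proved in Appendix~\ref{sec:app}.

For random variables $Y,Z$ with finite ranges, the \emph{correlation} $\cor(Y,Z)$ is the least $\lambda\ge0$ such that $\Cov(f(Y),f'(Z))\le\lambda\sqrt{\Var f(Y)\Var f'(Z)}$ for all real functions $f,f'$. If $\mathcal E$ is an event determined by $Y$ and $\mathcal E'$ is an event determined by $Z$, then
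\begin{equation}\label{eq:mix}
\Pr[\mathcal E\cap\mathcal E']\le\Pr[\mathcal E]\Pr[\mathcal E']+\cor(Y,Z)\sqrt{\Pr[\mathcal E]\Pr[\mathcal E']}.
\end{equation}

A \emph{$d$-partite complex} is a nonempty set of tuples $X\subseteq V_1\times\dots\times V_d$, where the $V_i$ are disjoint finite sets and each of their elements occurs in some tuple. The \emph{degree} $\deg(v)$ of an element is the number of tuples containing it.

Suppose we fix the values of at most $d-2$ coordinates (possibly none), consistently with some tuple of $X$. The resulting \emph{link graph} has as its nodes the possible values of the other coordinates. The weight of a pair of nodes is the number of tuples that contain both of them and all the fixed values.

\begin{theorem}[\cite{KO18}]\label{thm:ko}
For every $d\ge3$ and $\lambda_0>0$ there is a number $\Delta$ such that there are $d$-partite complexes with arbitrarily many tuples, with all degrees at most $\Delta$, in which the random walk on every link graph has second-largest eigenvalue at most $\lambda_0$.
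\end{theorem}

Let $(Y_1,\dots,Y_d)$ be a uniformly random tuple of $X$. We call $X$ \emph{$\lambda$-mixing} if the following holds for all disjoint $S,T\subseteq[d]$ and all $i\notin S\cup T$: conditioned on any value of $(Y_j)_{j\in S}$, the correlation between $Y_i$ and $(Y_j)_{j\in T}$ is at most $\lambda$.

\begin{proposition}\label{prop:mixing}
The complexes in Theorem~\ref{thm:ko} are $d^2\lambda_0$-mixing.
\end{proposition}

The next fact says that two nearly independent short lists can only share popular items.

\begin{proposition}\label{prop:twolists}
Let $\cor(Y,Z)\le\lambda$, and let $B(Y)$ and $B'(Z)$ be sets of size at most $M$. For any $\theta>0$ there is a fixed set $B^*$ of size at most $M/\theta$ such that
$$
\Pr[B(Y)\cap B'(Z)\not\subseteq B^*]\le(\theta+\lambda)M .
$$
\end{proposition}

The last fact comes from the rotation argument of Maurey and Pisier \cite{Pis86}. Let $J$ be a finite set and let $g'$ be a standard Gaussian vector in $\R^J$. For a bounded Lipschitz function $f:\R^J\to\R$, define the vector field
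$$
(Rf)(g)=\int_0^{\pi/2}\E_{g'}\bigl[f(g\cos\theta+g'\sin\theta)\,g'\bigr]\,d\theta\ \in\R^J .
$$

\begin{proposition}\label{prop:gauss}
The operator $R$ is linear and has the following properties.
\begin{enumerate}
\item[(i)] $\|(Rf)(g)\|_2\le2\|f\|$ at every point $g$.
\item[(ii)] If $f$ does not depend on some coordinate, then that coordinate of $Rf$ is zero.
\item[(iii)] For a standard Gaussian vector $g$, we have $\Var f(g)=\E\langle\nabla f(g),(Rf)(g)\rangle$.
\end{enumerate}
\end{proposition}

\subsection{Choice of parameters}\label{sec:param}
For an integer $D\ge2$, put $\tau=D^{1/3}$. Let $Z_i$, for $i\in\Zk$, be independent random variables, each a sum of $D$ independent uniform numbers in $[-1,1]$. Define
$$
\beta=\Pr\bigl[\,|Z_i-Z_{i'}|\le4\tau+2\text{ for some }i\ne i'\,\bigr],\qquad
\beta'=\frac{32\sqrt D}{\eps(\tau-1)^2}.
$$
As $D$ grows, $\beta'\to0$, and $\beta\to0$ by the central limit theorem. We fix $D$ so that
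\begin{equation}\label{eq:D}
\beta\le\eps\qquad\text{and}\qquad\beta'<\eps/(2k).
\end{equation}
Next we set
$$
\eta=\frac1{12D^2},\qquad M_0=16D^4,\qquad M_{i+1}=\frac{2DM_i^2}{\eta},\qquad M=M_D,\qquad
\rho=\frac{\eta}{3M^2},\qquad\lambda=\frac\rho4 .
$$
Note that $\lambda\le\eta/(2DM)$.

By Theorem~\ref{thm:ko} and Proposition~\ref{prop:mixing}, there are a constant $\Delta$ and arbitrarily large $\lambda$-mixing $(D+2)$-partite complexes with degrees at most $\Delta$. Fix a prime $q>\max\{\Delta,2^{1/\rho}\}$, and put $K=2D\Delta$. Everything chosen so far is a constant.

Finally, let $X$ be one of these complexes. We write
$$
m=|X|,\qquad r=\frac{\rho^2m}{32\Delta},
$$
and assume that $m$ is large enough that $r\ge(k+1)K$. We write a tuple of $X$ as
$$
e=(v,v',u_1,\dots,u_D).
$$
The elements of the first two parts are called \emph{sites}, and those of the other $D$ parts are called \emph{views}.

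\section{A linear system on the complex}\label{sec:system}
An \emph{assignment} $p$ gives each site $v$ a polynomial $p_v$ over $\Fq$ with $\lfloor\rho\deg(v)\rfloor$ coefficients, that is, of degree less than $\lfloor\rho\deg(v)\rfloor$. (If this number is zero, then $p_v=0$.) The assignments form a vector space $\Omega$ of dimension at most $2\rho m$. For each site $v$, choose distinct points $\xi_{v,e}\in\Fq$, one for each tuple $e$ containing $v$. This is possible because $q>\Delta$.

\rulebox{The equation of a tuple.}{For $e=(v,v',u_1,\dots,u_D)\in X$ and a right-hand side $b_e\in\Fq$, the equation of $e$ is
$$\ell_e(p):=p_v(\xi_{v,e})-p_{v'}(\xi_{v',e})=b_e .$$}

\begin{proposition}\label{prop:unsat}
The vector $b$ can be chosen so that the following holds. Suppose each site $v$ has a list $L(v)$ of at most $M$ of its possible values. Then there are at most $\eta m$ tuples whose equation is satisfied by some pair in $L(v)\times L(v')$.
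\end{proposition}
\begin{proof}
Choose $b$ uniformly at random. A fixed assignment satisfies at least $3\rho m$ equations with probability at most $2^mq^{-3\rho m}$. There are at most $q^{2\rho m}$ assignments, and $2q^{-\rho}<1$. So for some $b$, every assignment satisfies fewer than $3\rho m$ equations.

Given the lists, pick each $p_v$ independently and uniformly from $L(v)$, or arbitrarily if $L(v)$ is empty. Each of the tuples in question is satisfied with probability at least $M^{-2}$. So there are at most $3\rho M^2m=\eta m$ of them.
\end{proof}

We fix such a vector $b$ for the rest of the paper.

\subsection{Expansion of the equations}
For a linear form $\ell$ on $\Omega$, let $|\ell|$ be the number of sites on which it depends. For $y\in\Fq^X$, let $|y|$ be the size of its support, and let $\partial y=\sum_ey_e\ell_e$.

\begin{lemma}\label{lem:expand}
If $|y|\le\rho^2m/4$, then $|y|\le2\Delta|\partial y|$.
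\end{lemma}
\begin{proof}
Let $d_v$ be the number of tuples in the support of $y$ that contain the site $v$. Call $v$ \emph{heavy} if $d_v>\rho\deg(v)$, and \emph{light} if $1\le d_v\le\rho\deg(v)$. At a light site, the $d_v$ evaluations of $p_v$ are linearly independent, by interpolation. Hence $\partial y$ depends on every light site.

In each of the first two parts, the degrees of the heavy sites add up to at most $|y|/\rho$. By \eqref{eq:mix}, the number of tuples with two heavy sites is at most
$$
m\Bigl(\frac{|y|^2}{\rho^2m^2}+\frac{\lambda|y|}{\rho m}\Bigr)\le\frac{|y|}4+\frac{|y|}4 .
$$
So at least $|y|/2$ tuples in the support of $y$ contain a light site. There are therefore at least $|y|/(2\Delta)$ light sites.
\end{proof}

In particular, each form $\ell_e$ is nonzero. Call $y$ \emph{short} if $|y|\le\rho^2m/8=4\Delta r$. Lemma~\ref{lem:expand} has the following immediate consequence.

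\begin{observation}\label{obs:short}
Let $y,y'$ be short. If $\partial y=\partial y'$, then $y=y'$. If $|\partial(y\pm y')|\le2r$, then $y\pm y'$ is short.
\end{observation}

\subsection{The pseudo-expectation}
Let $\omega$ be a primitive complex $q$-th root of unity. The characters $\chi_\ell(p)=\omega^{\ell(p)}$ form a basis for the complex functions on $\Omega$. Define a linear functional by
$$
\pE_\Omega[\chi_\ell]=\begin{cases}\omega^{y\cdot b}&\text{if $\ell=\partial y$ for a short $y$,}\\0&\text{otherwise.}\end{cases}
$$
By Observation~\ref{obs:short}, this is well defined and $\pE_\Omega[1]=1$. It commutes with complex conjugation, so it is real on real functions.

\begin{proposition}\label{prop:psd}
If $f$ is a sum of functions that each depend on at most $r$ sites, then $\pE_\Omega[|f|^2]\ge0$.
\end{proposition}
\begin{proof}
We can write $f=\sum_{|\ell|\le r}\hat f(\ell)\chi_\ell$. Among the forms with $|\ell|\le r$, put $\ell\equiv\ell'$ if $\ell-\ell'=\partial y$ for a short $y$. This relation is reflexive and symmetric, and it is transitive by Observation~\ref{obs:short}.

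In each class, choose a representative $\ell_0$ and write $\ell-\ell_0=\partial y_\ell$ with $y_\ell$ short. For $\ell\equiv\ell'$ the vector $y_\ell-y_{\ell'}$ is short, again by Observation~\ref{obs:short}, so $\pE_\Omega[\chi_{\ell-\ell'}]=\omega^{(y_\ell-y_{\ell'})\cdot b}$. For $\ell\not\equiv\ell'$ this value is zero. Hence
\[
\pE_\Omega[|f|^2]=\sum_{\text{classes }C}\Bigl|\sum_{\ell\in C}\hat f(\ell)\,\omega^{y_\ell\cdot b}\Bigr|^2\ge0.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:local}
Let $S$ be a set of at most $r$ sites. On the functions that depend only on $S$, the functional $\pE_\Omega$ is the expectation under a probability distribution on assignments to $S$. Every assignment in its support satisfies all the equations whose two sites lie in $S$.
\end{proposition}
\begin{proof}
A nonnegative function depending only on $S$ is the square of another such function, so the first claim follows from Proposition~\ref{prop:psd}. The indicator of the equation of $e$ is $\frac1q\sum_{a\in\Fq}\omega^{-ab_e}\chi_{a\ell_e}$. Vectors with at most one nonzero entry are short, so $\pE_\Omega$ gives this indicator the value $1$.
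\end{proof}

\begin{proposition}\label{prop:transfer}
Consider a 0/1 program in which every constraint involves at most $k$ variables. Suppose that $z(p)$ is a feasible solution for every $p\in\Omega$, and that each coordinate of $z(p)$ depends on at most $K$ sites. If $(t+k)K\le r$, then $f\mapsto\pE_\Omega[f(z(p))]$ is a level-$t$ pseudo-expectation.
\end{proposition}
\begin{proof}
Let $f$ have degree at most $t$, and let $Q$ be a constraint or the constant $1$. Since $Q(z(p))\ge0$ for all $p$, the function $\sqrt{Q(z(p))}\,f(z(p))$ is real. Expanding $f$ into monomials writes it as a sum of functions of at most $(t+k)K$ sites each. Now apply Proposition~\ref{prop:psd}.
\end{proof}

\section{Analysis of score functions}\label{sec:scores}
The \emph{domain} $\dom(u)$ of a view $u$ is the set of sites that lie in a common tuple with $u$. It has at most $2\Delta$ elements. A \emph{label} of $u$ is an assignment to $\dom(u)$ which satisfies the equations of all the tuples containing $u$. There are at most $N=q^{2\Delta^2}$ labels, and we identify them with distinct numbers in $[N]$, separately for each view. For $p\in\Omega$, let $\lab_u(p)$ be the restriction of $p$ to $\dom(u)$ if this restriction is a label, and let $\lab_u(p)=\bot$ otherwise.

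For a tuple $e=(v,v',u_1,\dots,u_D)$, let $S_e=\bigcup_j\dom(u_j)$, so that $|S_e|\le K$. Note that every $\dom(u_j)$ contains both $v$ and $v'$. Let $J=[D]\times[N]\times\Zk$.

\rulebox{Score functions.}{For a tuple $e=(v,v',u_1,\dots,u_D)$ and weights $x\in[-1,1]^J$, define $F_{e,x}:\Omega\times\Zk\to\R$ by
$$F_{e,x}(p,i)=\sum_{j\,:\,\lab_{u_j}(p)\ne\bot}x\bigl(j,\lab_{u_j}(p),i\bigr).$$}

The function $F_{e,x}$ depends on $p$ only through the sites in $S_e$, and $\|F_{e,x}\|\le D$. This section is devoted to the following concentration bound.

\begin{theorem}\label{thm:var}
Let $\mathcal S$ be a finite nonempty set of score functions, and let $h_e(x)=\dist(F_{e,x},\mathcal S)$. For $e$ uniform in $X$ and $x$ uniform in $[-1,1]^J$, we have
$$
\E_e\bigl[\Var_x h_e(x)\bigr]\le4\sqrt D .
$$
\end{theorem}

\subsection{Lists that ignore one view}
In this subsection, $e=(v,v',u_1,\dots,u_D)$ is a uniformly random tuple.

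\begin{lemma}\label{lem:agree}
For each $j\in[D]$, let $L_j$ be a set of size at most $M_0$ that is determined by $(v,u_{-j})$. Then there are sets $L(v)$ of size at most $M$, determined by $v$ alone, such that
$$
\Pr\bigl[L_1\cap\dots\cap L_D\not\subseteq L(v)\bigr]\le\eta .
$$
The same holds with $v'$ in place of $v$.
\end{lemma}
\begin{proof}
We remove the dependence on the views one at a time. For $i=0,\dots,D-1$, we build a set $B_i$ of size at most $M_i$ that is determined by $(v,u_1,\dots,u_{D-1-i})$. Start with $B_0=L_D$.

Given $B_i$ with $i\le D-2$, let $j=D-1-i$ and condition on $(v,u_1,\dots,u_{j-1})$. Then $B_i$ is a function of $u_j$, and $L_j$ is a function of $(u_{j+1},\dots,u_D)$. Since $X$ is $\lambda$-mixing, we can apply Proposition~\ref{prop:twolists} with size bound $M_i$ and with $\theta=\eta/(2DM_i)$. It gives a set $B_{i+1}$, determined by the conditioned values, of size at most $M_i/\theta=M_{i+1}$. This set satisfies
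$$
\Pr[B_i\cap L_j\not\subseteq B_{i+1}]\le(\theta+\lambda)M_i\le\eta/D .
$$
If none of these $D-1$ events occurs, then by induction every $B_i$ contains $L_1\cap\dots\cap L_D$. So we can take $L(v)=B_{D-1}$.
\end{proof}

\begin{proposition}\label{prop:lists}
For each $j\in[D]$, let $L_j$ be a set of at most $M_0$ values for $v$, determined by $(v,u_{-j})$. Likewise, let $L'_j$ be a set of at most $M_0$ values for $v'$, determined by $(v',u_{-j})$. Then the probability that some pair in $\bigl(\bigcap_jL_j\bigr)\times\bigl(\bigcap_jL'_j\bigr)$ satisfies the equation of $e$ is at most $3\eta$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:agree} to both families. Discard from each resulting list any item that is not a possible value for its site. Except with probability $2\eta$, a pair as in the statement lies in $L(v)\times L(v')$. By Proposition~\ref{prop:unsat}, this product contains a satisfying pair with probability at most $\eta$.
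\end{proof}

\subsection{Bounding the variance}
\begin{proof}[Proof of Theorem~\ref{thm:var}]
Let $\Phi$ be the standard normal distribution function, and let $\varphi=2\Phi-1$. Then $0<\varphi'<1$. If $g\in\R^J$ is a standard Gaussian vector, then $\varphi(g)$, taken coordinatewise, is uniform in $[-1,1]^J$. Put $f_e(g)=h_e(\varphi(g))$. This function is Lipschitz and takes values in $[0,2D]$. By Proposition~\ref{prop:gauss}(iii), it suffices to show that
\begin{equation}\label{eq:goal}
\E_{e,g}\,\bigl\langle\nabla f_e(g),(Rf_e)(g)\bigr\rangle\le4\sqrt D .
\end{equation}

\smallskip\noindent\textbf{The gradient.}
The function $h_e(x)$ is a minimum of maxima of the finitely many affine functions $x\mapsto\pm(F_{e,x}(p,i)-F'(p,i))$, where $F'\in\mathcal S$, $p\in\Omega$ and $i\in\Zk$. Away from finitely many hyperplanes, it agrees locally with one of them. So for almost every $g$, there are $p\in\Omega$ and $i\in\Zk$, depending on $e$ and $g$, such that $\nabla f_e(g)$ is supported on
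$$
T=\bigl\{(j,\lab_{u_j}(p),i)\;:\;j\in[D],\ \lab_{u_j}(p)\ne\bot\bigr\}
$$
and has entries of absolute value at most $1$. We have $|T|\le D$, and
\begin{equation}\label{eq:grad}
\bigl\langle\nabla f_e(g),(Rf_e)(g)\bigr\rangle\le\sum_{\kappa\in T}\bigl|(Rf_e)(g)_\kappa\bigr| .
\end{equation}

\smallskip\noindent\textbf{The lists.}
For $j\in[D]$, define $f_e^j$ in the same way as $f_e$, but with the $j$-th term left out of the score function. The set $\mathcal S$ is unchanged. Then $f_e^j$ depends on $e$ only through $u_{-j}$, and it does not depend on the coordinates $(j,\cdot,\cdot)$ of $g$. Also
$$
\|f_e^j\|\le2D\qquad\text{and}\qquad\|f_e-f_e^j\|\le1,
$$
the latter because the omitted term has supremum norm at most $1$. Let
$$
P_j=\bigl\{\kappa\in J\;:\;|(Rf_e^j)(g)_\kappa|\ge1/D\bigr\}.
$$
Proposition~\ref{prop:gauss}(i) gives $\|(Rf_e^j)(g)\|_2\le4D$, so $|P_j|\le16D^4=M_0$. By Proposition~\ref{prop:gauss}(ii), every $(j',a,i')\in P_j$ has $j'\ne j$.

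Whenever $(j',a,i')\in P_j$ and $a$ is a label of $u_{j'}$, this label gives values to both $v$ and $v'$. Let $L_j$ and $L'_j$ be the sets of values obtained in this way for $v$ and $v'$, respectively. For fixed $g$, the set $L_j$ is determined by $(v,u_{-j})$, and $L'_j$ is determined by $(v',u_{-j})$.

Call $(e,g)$ \emph{exceptional} if some pair in $\bigl(\bigcap_jL_j\bigr)\times\bigl(\bigcap_jL'_j\bigr)$ satisfies the equation of $e$. We bound the right side of \eqref{eq:grad} in two cases.

\smallskip\noindent\textbf{Case I: $\boldsymbol{(e,g)}$ is exceptional.}
By Cauchy--Schwarz, the sum is at most $\sqrt D\,\|(Rf_e)(g)\|_2\le4D^{3/2}$. By Proposition~\ref{prop:lists}, applied for each fixed $g$, this case has probability at most $3\eta=1/(4D^2)$. So it contributes at most $1$ to \eqref{eq:goal}.

\smallskip\noindent\textbf{Case II: $\boldsymbol{(e,g)}$ is not exceptional.}
We claim that $T\cap P_j=\emptyset$ for some $j$. Suppose not. Then for each $j$, some restriction of $p$ is among the labels used to form $L_j$ and $L'_j$. Hence $p_v\in\bigcap_jL_j$ and $p_{v'}\in\bigcap_jL'_j$. Furthermore $T\ne\emptyset$, so $p$ restricts to a label of some view of $e$, and therefore satisfies the equation of $e$. This makes $(e,g)$ exceptional, a contradiction.

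For such a $j$, write $Rf_e=Rf_e^j+R(f_e-f_e^j)$. Then
$$
\sum_{\kappa\in T}\bigl|(Rf_e)(g)_\kappa\bigr|\le\frac{|T|}{D}+\sqrt{|T|}\;\bigl\|R(f_e-f_e^j)(g)\bigr\|_2\le1+2\sqrt D .
$$
The index $j$ depends on $g$. This causes no difficulty, because Proposition~\ref{prop:gauss}(i) holds at every point.

\smallskip
Together, the two cases bound the left side of \eqref{eq:goal} by $2+2\sqrt D\le4\sqrt D$.
\end{proof}

\section{Building the hypergraph}\label{sec:graph}
Divide $[-1,1]$ into $D$ intervals of equal length, and let $\Gamma$ be the set of their midpoints. For $x\in[-1,1]^J$, let $\hat x\in\Gamma^J$ be its coordinatewise rounding. Each coordinate moves by at most $1/D$, so
\begin{equation}\label{eq:round}
\|F_{e,x}-F_{e,\hat x}\|\le1 .
\end{equation}
If $x$ is uniform in $[-1,1]^J$, then $\hat x$ is uniform in $\Gamma^J$.

For $s\in\Zk$, define the shifted weights $x^s(j,a,i)=x(j,a,i+s)$. Thus $F_{e,x^s}(p,i)=F_{e,x}(p,i+s)$. We call a pair $(e,x)\in X\times[-1,1]^J$ \emph{separated} if $\|F_{e,x^s}-F_{e,x^{s'}}\|>4\tau$ for all $s\ne s'$.

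\rulebox{The hypergraph $H$.}{The vertex set is $W=X\times\Gamma^J$. For a vertex $w=(e,x)$ we write $F_w=F_{e,x}$. Vertices $w_0,\dots,w_{k-1}$ form an edge if there is a separated pair $(e,x)$ with
$$\|F_{w_s}-F_{e,x^s}\|\le\tau\qquad\text{for every }s\in\Zk .$$}

Separation forces $w_0,\dots,w_{k-1}$ to be distinct, so $H$ is $k$-uniform. We call $\{e\}\times\Gamma^J$ the \emph{cloud} of $e$. All clouds have the same constant size, and so $n=\Theta(m)$.

\subsection{Structural properties}
We say that $p\in\Omega$ is \emph{good for $e$} if $\lab_{u_j}(p)\ne\bot$ for every view $u_j$ of $e$. This depends only on the sites in $S_e$. By Proposition~\ref{prop:local}, the distribution that $\pE_\Omega$ induces on $S_e$ is supported on good assignments. In particular, good assignments exist.

\begin{observation}\label{obs:sep}
Fix $e$, and let $x$ be uniform in $[-1,1]^J$. If $p$ is good for $e$, then $(F_{e,x}(p,i))_{i\in\Zk}$ is distributed as $(Z_i)_{i\in\Zk}$. Moreover, $(e,x)$ is separated with probability at least $1-\beta$.
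\end{observation}
\begin{proof}
The $k$ values are sums over disjoint sets of $D$ coordinates of $x$. For the second claim, fix any good $p$ and note that $F_{e,x^s}(p,0)=F_{e,x}(p,s)$.
\end{proof}

\begin{proposition}\label{prop:degree}
The maximum degree of $H$ is bounded by a constant.
\end{proposition}
\begin{proof}
Consider an edge defined by a separated pair $(e,x)$, and suppose $w_s$ lies in the cloud of $e'$. We claim that $S_{e'}$ meets $S_e$.

All shifts of $F_{e,x}$ have the same norm, which exceeds $2\tau$ by separation. So we can choose $(p,i)$ with $|F_{e,x^s}(p,i)|>2\tau$. Since $\ell_e\ne0$, we can change $p$ on the two sites of $e$ to obtain an assignment $p'$ that violates the equation of $e$. Then $p'$ restricts to a label of no view of $e$, so $F_{e,x^s}(p',i)=0$. If $S_{e'}$ were disjoint from $S_e$, we would have $F_{w_s}(p,i)=F_{w_s}(p',i)$. This contradicts $\|F_{w_s}-F_{e,x^s}\|\le\tau$.

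Each site lies in the domains of at most $D\Delta$ views, and hence in at most $D\Delta^2$ of the sets $S_e$. So each $S_e$ meets at most $KD\Delta^2$ of these sets. By the claim, the edges through a given vertex lie within a constant number of clouds.
\end{proof}

\subsection{Independent sets are small}
\begin{lemma}\label{lem:sound}
Every set $I\subseteq W$ with $|I|\ge\eps n$ contains an edge.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:var} to $\mathcal S=\{F_w:w\in I\}$. For at least an $\eps/2$ fraction of the tuples $e$, the set $I$ contains at least an $\eps/2$ fraction of the cloud of $e$. One of these tuples must have $\Var_xh_e(x)\le8\sqrt D/\eps$. Fix it. By Chebyshev's inequality,
\begin{equation}\label{eq:cheb}
\Pr_x\bigl[\,|h_e(x)-\E h_e|>(\tau-1)/2\,\bigr]\le\beta' .
\end{equation}

By \eqref{eq:round}, we have $h_e(x)\le1$ whenever $(e,\hat x)\in I$. This has probability at least $\eps/2>\beta'$, so \eqref{eq:cheb} implies $\E h_e\le1+(\tau-1)/2$. Using \eqref{eq:cheb} again, we get $\Pr[h_e(x)>\tau]\le\beta'$.

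Each shift $x^s$ is also uniform, and $k\beta'+\beta<1$ by \eqref{eq:D}. By Observation~\ref{obs:sep} and the union bound, there is an $x$ such that $(e,x)$ is separated and $h_e(x^s)\le\tau$ for all $s$. For each $s$, choose $w_s\in I$ with $\|F_{w_s}-F_{e,x^s}\|\le\tau$. These vertices form an edge.
\end{proof}

\section{The SoS solution and finishing up}
For an assignment $p\in\Omega$, we say that a vertex $w$ has \emph{color} $i\in\Zk$ if
$$
F_w(p,i)>F_w(p,i')+2\tau\qquad\text{for all }i'\ne i .
$$
If there is no such $i$, then $w$ is \emph{uncolored}. For $w$ in the cloud of $e$, the outcome depends only on the at most $K$ sites in $S_e$.

\begin{proposition}\label{prop:rainbow}
For every $p\in\Omega$, the colored vertices of any edge have distinct colors.
\end{proposition}
\begin{proof}
Let the edge $\{w_0,\dots,w_{k-1}\}$ be defined by $(e,x)$, and let $i^*$ maximize $F_{e,x}(p,\cdot)$. For all $s$ and $i$,
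$$
F_{w_s}(p,i)\le F_{e,x}(p,i+s)+\tau\le F_{e,x}(p,i^*)+\tau\le F_{w_s}(p,i^*-s)+2\tau .
$$
So the only color that $w_s$ can have is $i^*-s$.
\end{proof}

\begin{proposition}\label{prop:count}
Let $n_0(p)$ be the number of vertices of color $0$, and let $n_\bot(p)$ be the number of uncolored vertices. Then $\pE_\Omega[n_0]\le n/k$ and $\pE_\Omega[n_\bot]\le\eps n$.
\end{proposition}
\begin{proof}
The contribution of the cloud of $e$ to either count depends only on $S_e$. By Proposition~\ref{prop:local}, it is enough to bound this contribution for each $p$ that is good for $e$.

Shifting the weights permutes the cloud and permutes the colors cyclically. So at most a $1/k$ fraction of the cloud has color $0$. Next, let $x$ be uniform. By Observation~\ref{obs:sep}, with probability at least $1-\beta$ the $k$ values $F_{e,x}(p,i)$ differ pairwise by more than $4\tau+2$. In that event $(e,\hat x)$ is colored, by \eqref{eq:round}. So at most a $\beta\le\eps$ fraction of the cloud is uncolored.
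\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:sound} gives $\vc(H)\ge(1-\eps)n$, and Proposition~\ref{prop:degree} bounds the degrees.

For $p\in\Omega$, set $z_w(p)=1$ if $w$ is uncolored or has color $0$, and $z_w(p)=0$ otherwise. By Proposition~\ref{prop:rainbow}, an edge with no uncolored vertex contains all $k$ colors. So $z(p)$ is a vertex cover for every $p$. Proposition~\ref{prop:transfer} now gives a pseudo-expectation of level $t=\lfloor r/K\rfloor-k$. By Proposition~\ref{prop:count}, its objective value is $\pE_\Omega[n_0+n_\bot]\le(1/k+\eps)n$.

Both $r$ and $n$ are constant multiples of $m$. So $t\ge cn$ for a constant $c>0$ once $m$ is large, and $m$ can be taken arbitrarily large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oct}]
By Lemma~\ref{lem:sound}, an induced bipartite subgraph has fewer than $2\eps n$ vertices. For the SoS solution, let $z_{w,i}(p)$ indicate that $w$ has color $i$. This is feasible for every $p$ by Proposition~\ref{prop:rainbow}. Propositions~\ref{prop:transfer} and~\ref{prop:count} give a pseudo-expectation of the same level $t$, with value $\pE_\Omega[n_\bot]\le\eps n$.
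\end{proof}

\appendix
\section{Proofs of the preliminary facts}\label{sec:app}

\begin{proof}[Proof of Proposition~\ref{prop:mixing}]
We first treat two single coordinates. Condition on the values of some coordinates, leaving $s\ge2$ of them free, and let $i\ne j$ be free. Suppose $f(Y_i)$ and $f'(Y_j)$ have mean zero and variance one. Let $\psi$ be the function on the link graph that equals $f$ on part $i$, equals $f'$ on part $j$, and is zero elsewhere.

A stationary step of the walk is obtained by choosing a random tuple and a random ordered pair of distinct free coordinates. So $\psi$ has mean zero and second moment $2/s$. The expected product of its values at the two ends of a step is $\frac{2}{s(s-1)}\E[f(Y_i)f'(Y_j)]$. The eigenvalue bound gives $\E[f(Y_i)f'(Y_j)]\le(s-1)\lambda_0$. Hence, under any such conditioning, $\cor(Y_i,Y_j)\le d\lambda_0$.

For the general case we use the fact that $\cor(Y,Z)\le\lambda$ if and only if $\Var\E[f(Y)\mid Z]\le\lambda^2\Var f(Y)$ for all $f$. Condition on $(Y_j)_{j\in S}$, and reveal the coordinates in $T$ one at a time. The conditional expectations of $f(Y_i)$ form a martingale. By the first part, given the past, each increment has second moment at most $(d\lambda_0)^2$ times the conditional variance of $f(Y_i)$. On average this is at most $(d\lambda_0)^2\Var f(Y_i)$. There are at most $d$ increments and they are orthogonal. So the correlation is at most $\sqrt d\cdot d\lambda_0\le d^2\lambda_0$.
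\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twolists}]
For an item $a$, let $\pi_a=\Pr[a\in B(Y)]$ and $\pi'_a=\Pr[a\in B'(Z)]$. Both sequences have sum at most $M$. Let $B^*=\{a:\pi_a\ge\theta\}$, which has at most $M/\theta$ elements. By the union bound, \eqref{eq:mix} and Cauchy--Schwarz, the probability in question is at most
\[
\sum_{a\notin B^*}\Bigl(\pi_a\pi'_a+\lambda\sqrt{\pi_a\pi'_a}\Bigr)\le\theta M+\lambda M.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gauss}]
Linearity is clear. For a unit vector $a$, we have $|\langle a,(Rf)(g)\rangle|\le\frac\pi2\|f\|\,\E|\langle a,g'\rangle|\le2\|f\|$. This gives (i). For (ii), the relevant coordinate of $g'$ has mean zero and is independent of $f(g\cos\theta+g'\sin\theta)$.

For (iii), let $G,G'$ be independent standard Gaussian vectors, and put
$$
g_\theta=G\cos\theta+G'\sin\theta,\qquad g'_\theta=G\sin\theta-G'\cos\theta .
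$$
For each $\theta$, these are again independent standard Gaussian vectors. We also have $\frac{d}{d\theta}g_\theta=-g'_\theta$ and $G=g_\theta\cos\theta+g'_\theta\sin\theta$.

Since $f$ is Lipschitz, it is differentiable almost everywhere, and $\theta\mapsto f(g_\theta)$ is absolutely continuous. By Fubini's theorem, with probability one $f$ is differentiable at $g_\theta$ for almost every $\theta$. So, with probability one,
$$
f(G)-f(G')=\int_0^{\pi/2}\langle\nabla f(g_\theta),g'_\theta\rangle\,d\theta .
$$
Multiplying by $f(G)$ and taking expectations gives
\[
\Var f(G)=\int_0^{\pi/2}\E\bigl[f(g\cos\theta+g'\sin\theta)\,\langle\nabla f(g),g'\rangle\bigr]\,d\theta=\E\langle\nabla f(g),(Rf)(g)\rangle.\qedhere
\]
\end{proof}

\begin{thebibliography}{GMPT10}
\small
\bibitem[ABLT06]{ABLT06} S.~Arora, B.~Bollob\'as, L.~Lov\'asz, and I.~Tourlakis. Proving integrality gaps without knowing the linear program. \emph{Theory of Computing}, 2006.

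\bibitem[ABS15]{ABS15} S.~Arora, B.~Barak, and D.~Steurer. Subexponential algorithms for Unique Games and related problems. \emph{J. ACM}, 2015.

\bibitem[BK10]{BK10} N.~Bansal and S.~Khot. Inapproximability of hypergraph vertex cover and applications to scheduling problems. In \emph{ICALP}, 2010.

\bibitem[BRS11]{BRS11} B.~Barak, P.~Raghavendra, and D.~Steurer. Rounding semidefinite programming hierarchies via global correlation. In \emph{FOCS}, 2011.

\bibitem[CMM09]{CMM09} M.~Charikar, K.~Makarychev, and Y.~Makarychev. Integrality gaps for Sherali--Adams relaxations. In \emph{STOC}, 2009.

\bibitem[DD19]{DD19} Y.~Dikstein and I.~Dinur. Agreement testing theorems on layered set systems. In \emph{FOCS}, 2019.

\bibitem[DFHT21]{DFHT21} I.~Dinur, Y.~Filmus, P.~Harsha, and M.~Tulsiani. Explicit SoS lower bounds from high-dimensional expanders. In \emph{ITCS}, 2021.

\bibitem[Din07]{Din07} I.~Dinur. The PCP theorem by gap amplification. \emph{J. ACM}, 2007.

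\bibitem[DK17]{DK17} I.~Dinur and T.~Kaufman. High dimensional expanders imply agreement expanders. In \emph{FOCS}, 2017.

\bibitem[GMPT10]{GMPT10} K.~Georgiou, A.~Magen, T.~Pitassi, and I.~Tourlakis. Integrality gaps of $2-o(1)$ for vertex cover SDPs in the Lov\'asz--Schrijver hierarchy. \emph{SIAM J. Comput.}, 2010.

\bibitem[Gri01]{Gri01} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.}, 2001.

\bibitem[HL22]{HL22} M.~Hopkins and T.-C.~Lin. Explicit lower bounds against $\Omega(n)$-rounds of Sum-of-Squares. In \emph{FOCS}, 2022.

\bibitem[KG98]{KG98} J.~Kleinberg and M.~X.~Goemans. The Lov\'asz theta function and a semidefinite programming relaxation of vertex cover. \emph{SIAM J. Discrete Math.}, 1998.

\bibitem[KMS18]{KMS18} S.~Khot, D.~Minzer, and M.~Safra. Pseudorandom sets in Grassmann graph have near-perfect expansion. In \emph{FOCS}, 2018.

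\bibitem[KO18]{KO18} T.~Kaufman and I.~Oppenheim. Construction of new local spectral high dimensional expanders. In \emph{STOC}, 2018.

\bibitem[KR08]{KR08} S.~Khot and O.~Regev. Vertex cover might be hard to approximate to within $2-\eps$. \emph{J. Comput. Syst. Sci.}, 2008.

\bibitem[Lau03]{Lau03} M.~Laurent. A comparison of the Sherali--Adams, Lov\'asz--Schrijver, and Lasserre relaxations for 0--1 programming. \emph{Math. Oper. Res.}, 2003.

\bibitem[MT18]{MT18} P.~Manurangsi and L.~Trevisan. Mildly exponential time approximation algorithms for vertex cover, balanced separator and uniform sparsest cut. In \emph{APPROX}, 2018.

\bibitem[OAI26]{OAI26} OpenAI. The factor-two hardness threshold for Vertex Cover. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[Pis86]{Pis86} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Mathematics 1206, Springer, 1986.

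\bibitem[Sch08]{Sch08} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. In \emph{FOCS}, 2008.

\bibitem[SS96]{SS96} M.~Sipser and D.~A.~Spielman. Expander codes. \emph{IEEE Trans. Inform. Theory}, 1996.

\bibitem[STT07]{STT07} G.~Schoenebeck, L.~Trevisan, and M.~Tulsiani. Tight integrality gaps for Lov\'asz--Schrijver LP relaxations of vertex cover and max cut. In \emph{STOC}, 2007.

\bibitem[Tul09]{Tul09} M.~Tulsiani. CSP gaps and reductions in the Lasserre hierarchy. In \emph{STOC}, 2009.
\end{thebibliography}

\end{document}
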